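# Continuity of the velocity of random walks in random environment: from strips to $\mathbb Z^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the law of large numbers for random walks in i.i.d. environments on $\mathbb Z^d$, $d\ge2$, holds uniformly over all laws with a given ellipticity constant, and remains uniform when $\mathbb Z^d$ is replaced by a wide strip. Consequently the velocity is a continuous function of the law, including at the boundary of the ballistic phase, and it is the uniform limit of the speeds on strips. We also show that the Kesten–Kozlov–Spitzer exponent of a ballistic law grows polynomially with the width. The main new tool is a bound on the number of attempts a walk needs to cross a slab. We combine it with the recently proved equivalence of directional transience and Sznitman's condition (T).

## 1. Introduction

Fix $d\ge2$ and $0<\kappa\le 1/(2d)$. For $m\in\mathbb N$ let $S_m=\mathbb Z\times(\mathbb Z/m\mathbb Z)^{d-1}$ be the *strip of width* $m$, and let $S_\infty=\mathbb Z^d$. An *environment* $\omega$ assigns to each $x\in S_m$ a probability vector $\omega_x$ on $\{\pm e_1,\dots,\pm e_d\}$. The walk $X_n$ jumps from $x$ to $x+e$ with probability $\omega_x(e)$. Its *quenched* law, started at $x$, is $\mathbb P_{\omega,x}$. We assume only that

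(A) the vectors $\omega_x$, $x\in S_m$, are independent with a common law $\mu$;

(B) $\omega_x(e)\ge\kappa$ for all $e$.

The laws $\mu$ satisfying (B) form a space $\mathcal M$ which is compact in the weak topology. We write $\mathbf P=\mathbf P_{\mu,m}$ both for the law of $\omega$ and for the *annealed* law of the walk started at $0$, and $\mathbf E$ for the expectation. The first coordinate of $X_n$ is denoted by $Z_n$.

For $m=1$ this is the nearest neighbour walk on $\mathbb Z$, with holding. Solomon [So] found its speed. If it is transient to the right, its behaviour is governed by the root $s>0$ of $\mathbf E(\omega_0(-e_1)/\omega_0(e_1))^s=1$. The speed vanishes for $s\le1$, and the annealed limit laws are non-Gaussian for $s<2$ [KKS]. Dolgopyat and Goldsheid [DG1] explained this by a Poisson process of traps, $s$ being the tail exponent of the occupation time of a site; see also [PS, ESTZ]. The theory extends to each fixed finite $m$, where the recurrence criterion, the speed and the exponent are expressed through products of random matrices [BG, G, Ro, DG2]. These results give no control as $m\to\infty$.

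On $\mathbb Z^d$ the main tools are regeneration times [SZ] and Sznitman's condition (T) [Sz2, Sz3, BDR, GR]. The following theorem was completed in 2026.

**Theorem 1** ([ZM, O1, O2, RRSW]). *Let $m=\infty$ and $\mu\in\mathcal M$. If $\mathbf P(Z_n\to+\infty)>0$, then this probability equals $1$ and condition (T) holds in the direction $e_1$. That is, for some $c>0$,*
$$\mathbf E\exp\Big(c\max_{k\le\tau_1}|X_k|\Big)<\infty,$$
*where $\tau_1$ is the first regeneration time (see Section 3.2).*

The zero–one law is due to Zerner and Merkl [ZM] for $d=2$ and is proved in [O1] for $d\ge3$. Condition (T) is Corollary 5 of Ramírez, Rolla, Sabot and Weng [RRSW], which builds on the ballisticity theorem of [O2]. The above form of (T) is equivalent to the usual one by [Sz3]. Together with [SZ, Z], the zero–one law shows that $X_n/n$ converges almost surely to a deterministic velocity $v(\mu)$.

Theorem 1 concerns one law on one graph. It leaves open whether $v(\mu)$ can jump to zero at the boundary of the ballistic phase. It also leaves open whether the theory of strips describes $\mathbb Z^d$ in the limit. Both questions require exchanging $n\to\infty$ with another limit, and there are two obstacles.

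– A walk might keep a speed of order one while returning to every hyperplane from farther and farther away. Its limit would then not be directionally transient. We exclude this by a new inequality (Theorem 4).

– A strip of finite width typically has traps with polynomial tails, and these could slow the walk down. We show that their exponent tends to infinity with the width (Theorem 3).

The second step follows known methods. The renormalization in Section 5 is modelled on [Sz3, BDR], where stability of ballisticity conditions on $\mathbb Z^d$ under perturbation originates. The parallel tubes in Section 6 are adapted from [Sz2, Sz3]. We give full proofs because we need constants which are uniform in both $\mu$ and $m$.

Our results have two limitations. They give no explicit modulus of continuity, and they do not decide recurrence or identify limit laws when $v(\mu)=0$. Note also that [O1, O2, RRSW] are preprints. They are used only through Theorem 1, and Sections 3–6 do not depend on them.

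Section 2 contains the statements and Section 3 some elementary facts. Theorem 4 is proved in Section 4. Sections 5 and 6 treat backtracking and traps. Theorems 2 and 3 are proved in Section 7, and the corollaries in the Appendix.

## 2. Main results

Put $V_\infty(\mu)=v(\mu)\cdot e_1$. For finite $m$ let $V_m(\mu)$ be the almost sure limit of $Z_n/n$, which exists and is deterministic [BG, G, Ro].

**Theorem 2.** *For every $\varepsilon>0$ and $K\ge1$ there are $C$ and $m_0$, depending only on $d,\kappa,\varepsilon,K$, such that*
$$\mathbf P_{\mu,m}\Big(\sup_{k\ge n}\Big|\frac{Z_k}{k}-V_\infty(\mu)\Big|>\varepsilon\Big)\le Cn^{-K}$$
*for all $\mu\in\mathcal M$, all $m_0\le m\le\infty$ and all $n\ge1$.*

No drift, symmetry or smallness of the disorder is assumed.

**Corollary 1.** *The velocity $v:\mathcal M\to\mathbb R^d$ is continuous, and*
$$\lim_{m\to\infty}\ \sup_{\mu\in\mathcal M}|V_m(\mu)-v(\mu)\cdot e_1|=0 .$$

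Thus the velocity never jumps at the ballistic transition. Moreover, the random matrix formulae of [G, Ro] determine the velocity on $\mathbb Z^d$ in the limit $m\to\infty$.

*Remark.* The common constant in (B) is needed. Modify $\mu$ so that, with probability $\delta$ each, a site gives weight $1-\delta^3$ to $e_1$ or to $-e_1$. On reaching a new layer, the walk meets a two-site trap of depth of order $\delta^{-3}$ with probability $\delta^2$. Hence the speed along $e_1$ is $O(\delta)$.

Ballisticity can be detected at a single time, by an event whose probability need not be close to one.

**Corollary 2.** *For every $w>0$ there is $n_0=n_0(d,\kappa,w)$ with the following property. If $\mathbf P_{\mu,\infty}(Z_n\ge wn)\ge w$ for some $n\ge n_0$, then $v(\mu)\cdot e_1\ge w/2$.*

For $h\in\mathbb R^d$ let $\mu^h$ be the law of the vector proportional to $\omega_0(e)\exp(h\cdot e)$.

**Corollary 3.** *For every $\mu\in\mathcal M$, the map $h\mapsto v(\mu^h)$ takes every value $y$ with $|y|_1<1$. In particular, any disorder can be brought to zero velocity by a constant field.*

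**Definition.** The *layer* $j$ is the set $\{x\in S_m:x_1=j\}$, and $T_j$ is its hitting time. Let $\xi$ be the total time the walk spends in layer $0$, and put
$$s_m(\mu)=\sup\{h\ge0:\ \mathbf E_{\mu,m}\,\xi^h<\infty\}.$$

For $m=1$ this is the exponent $s$ of [KKS, DG1].

**Theorem 3.** *For every $w>0$ there is $m_0=m_0(d,\kappa,w)$ such that the following holds whenever $V_\infty(\mu)\ge w$ and $m_0\le m\le\infty$.*

*(a) $s_m(\mu)\ge m^{1/100}/32$.*

*(b) Under $\mathbf P_{\mu,m}$, $(Z_n-nV_m(\mu))/\sqrt n$ converges in law to a centred Gaussian variable with variance $\sigma_m^2(\mu)>0$. The function $\sigma_\infty^2$ is continuous on $\{V_\infty\ge w\}$, and $\sigma_m^2\to\sigma_\infty^2$ uniformly on this set.*

*(c) If $\omega_0(-e_1)>\omega_0(e_1)$ with positive probability, then $s_m(\mu)\le C(\mu)\,m^{d-1}$.*

To state the main new estimate, fix $R\ge1$ and set
$$p_R=\mathbf P(T_R<T_{-1}).$$
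An *attempt at layer* $j\ge0$ is a piece of the trajectory which begins at time $T_j$, or at a later arrival in layer $j$ from layer $j-1$. It ends at the next visit to layer $j-1$ or layer $j+R$, and it *succeeds* in the second case. Let $M_j$ be the index of the first successful attempt, with $M_j=\infty$ if there is none.

**Theorem 4.** *Let $\mu$ and $m$ be arbitrary, and let $N,R\ge1$ be integers.*

*(a) On the event $T_j<\infty$,*
$$\mathbf P(M_j\le N\mid X_0,\dots,X_{T_j})\le 2N\,p_R^{1/N}.$$

*(b) If $p_R\le(32N)^{-N}$, then for $n\ge NR$*
$$\mathbf P\big(Z_k\ge 9k/N\text{ for some }k\ge n\big)\le 8R\,2^{-9n/(NR)}.$$

*Remark.* Only the first attempt takes place in an unexplored environment, so (a) does not follow from a union bound. It matters that the bound in (a) involves $R$ and $m$ only through $p_R$. Letting $R\to\infty$ in (b) shows that a walk with speed greater than $9/N$ never enters layer $-1$ with probability at least $(32N)^{-N}$.

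## 3. Preliminaries

We write $x=(x_1,x_\perp)$. The sup-distance from $x_\perp$ to $0$, taken on the torus if $m<\infty$, is $|x_\perp|$. We put $|x|=\max(|x_1|,|x_\perp|)$.

### 3.1. Weights of paths

A finite path $\gamma$ is a sequence of $|\gamma|$ steps. Its *weight* $W(\gamma)$ is the annealed probability that the walk begins with these steps. It does not depend on the starting site. It is a product of moments of $\mu$, one for each site from which $\gamma$ makes a step. This gives the following lemma.

**Lemma 3.1.** *(a) Suppose $\gamma'$ starts at the end of $\gamma$, and there is no site from which both paths make a step. Then $W(\gamma\gamma')=W(\gamma)W(\gamma')$.*

*(b) $W(\gamma)$ is continuous in $\mu$ and is the same for all $m>|\gamma|$.*

### 3.2. Regeneration

Let $D=\{Z_k\ge0\text{ for all }k\}$. A layer $j\ge1$ is a *regeneration layer* if $T_j<\infty$ and $Z_k\ge j$ for all $k\ge T_j$. Let $\tau_1<\tau_2<\dots$ be the hitting times of these layers.

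Suppose that $Z_n\to+\infty$ almost surely. Then $\mathbf P(D)>0$, all $\tau_i$ are finite, and they cut the trajectory into independent pieces. Each piece after the first has the law of the first piece conditioned on $D$. The proof in [SZ] rests on Lemma 3.1(a) and applies to every $S_m$.

As in Kesten's work on self-avoiding walks [K], call $\gamma$ a *bridge* of height $H(\gamma)\ge1$ if it goes from layer $0$ to layer $H(\gamma)$ and stays in the layers $0,\dots,H(\gamma)-1$ until its last step. Let $\mathcal I$ be the set of bridges which are not concatenations of two bridges. By Lemma 3.1(a), the probability that $D$ occurs and the first piece is $\gamma\in\mathcal I$ equals $W(\gamma)\mathbf P(D)$. Therefore
$$\text{each piece after the first equals }\gamma\in\mathcal I\text{ with probability }W(\gamma).\tag{3.1}$$

### 3.3. Comparison with a one dimensional walk

**Lemma 3.2.** *Fix $\omega$, a set $\Lambda\subset S_m$, and integers $L\ge1$ and $a<k<b$. Suppose that for $a<i<b$ the walk started at any site of $\Lambda$ in layer $iL$ hits layer $(i-1)L$ before layer $(i+1)L$ with probability at most $r_i<1$. Put*
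$$\rho_i=\frac{r_i}{1-r_i},\qquad \pi_a=1,\qquad \pi_i=\rho_{a+1}\cdots\rho_i .$$
*Start the walk in layer $kL$. The probability that it hits layer $aL$ before layer $bL$, staying in $\Lambda$ until then, is at most*
$$\varphi(k)=\sum_{i=k}^{b-1}\pi_i\Big/\sum_{i=a}^{b-1}\pi_i .$$

*Proof.* The function $\varphi$ is non-increasing, with $\varphi(a)=1$, $\varphi(b)=0$ and $\varphi(i)=r_i\varphi(i-1)+(1-r_i)\varphi(i+1)$. Observe $\varphi(Z/L)$ at the successive passages between neighbouring layers of the form $iL$. Stop at layers $aL$ and $bL$, and replace the value by $0$ if the walk leaves $\Lambda$ earlier. The resulting process is a non-negative supermartingale. ∎

## 4. Crossings of a slab: proof of Theorem 4

The idea is to separate a successful attempt from the earlier ones by a level set of a quenched harmonic function. Disjoint attempts are independent under the annealed law.

(a) Let $Q$ be the annealed law conditioned on a given trajectory up to time $T_j$. Under $Q$, given $\omega$, the walk after $T_j$ is still the quenched Markov chain. For $j-1\le x_1\le j+R$ put
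$$u(x)=\mathbb P_{\omega,x}(T_{j+R}<T_{j-1}),$$
and let $\varepsilon=p_R^{1/N}$. For $1\le k\le N$ let $A_k$ be the event that the $k$-th attempt exists and visits a site where $u\ge\varepsilon^{N-k}$. Let $F_k$ be the event that none of $A_1,\dots,A_{k-1}$ occurs. A successful attempt ends at a site where $u=1$, so
$$Q(M_j\le N)\le\sum_{k=1}^NQ(F_k\cap A_k).\tag{4.1}$$

Let $E_k$ be the event that $F_k$ occurs and the $k$-th attempt succeeds. Apply the quenched strong Markov property at the first time this attempt visits $\{u\ge\varepsilon^{N-k}\}$. We obtain
$$\varepsilon^{N-k}\,Q(F_k\cap A_k)\le Q(E_k).\tag{4.2}$$

On $F_k$ all earlier attempts lie in the set $G=\{u<\varepsilon^{N-k+1}\}$. We split $E_k$ into two cases.

If the $k$-th attempt visits $G$, we use the strong Markov property at its first visit there. The probability that it visits $G$ and then succeeds is at most $\varepsilon^{N-k+1}$.

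Otherwise the $k$-th attempt is disjoint from all earlier attempts. All other previous steps of the walk were made from layers below $j$. So the following event occurs: the $k$-th attempt succeeds, and it makes no step from a site from which the walk had stepped before this attempt began. This event depends on the trajectory only. By Lemma 3.1(a), its conditional probability given the trajectory up to the start of the attempt is a sum of weights of bridges of height $R$. It is therefore at most $p_R$.

Hence $Q(E_k)\le\varepsilon^{N-k+1}+\varepsilon^N\le2\varepsilon^{N-k+1}$. By (4.2), each term in (4.1) is at most $2\varepsilon$. This proves (a).

(b) Let $K\ge2$ be an integer, and split the layers $0\le j<(K-1)R$ into $R$ classes modulo $R$. The event $\{M_j\le N\}$ is determined by the trajectory up to $T_{j+R}$. By (a), its conditional probability given the trajectory up to $T_j$ is at most $1/16$. So the probability that it occurs for at least half of the $K-1$ layers of a given class is at most
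$$2^{K-1}16^{-(K-1)/2}=2^{1-K}.$$

Suppose this happens in no class, and $T_{KR}<\infty$. Then at least $(K-1)R/2$ layers are each visited more than $N$ times before $T_{KR}$. Consequently
$$\mathbf P(T_{KR}<NKR/4)\le R\,2^{1-K}.\tag{4.3}$$

Now suppose $Z_k\ge9k/N$ for some $k\ge n$, and take $K=\lfloor 9k/(NR)\rfloor$. Then $K\ge2$ and
$$T_{KR}\le k\le2NKR/9<NKR/4.$$
Summing (4.3) over $K\ge\lfloor9n/(NR)\rfloor$ gives (b). ∎

## 5. Backtracking

Consider the boxes
$$B_L(x)=\{y:\ |y_1-x_1|<L,\ |y_\perp-x_\perp|<L^3\}.$$
The walk leaves $B_L(x)$ *through the front* if its exit site is in layer $x_1+L$. Let $q_L(x)$ be the quenched probability that the walk started at $x$ fails to do so. Put $a(L)=\mathbf E\,q_L(0)$.

**Lemma 5.1.** *There is $L_*=L_*(d,\kappa)$ such that the following holds for all $\mu$ and $m$. If $L\ge L_*$ and $a(L)\le\exp(-L^{0.99})$, then $a(L')\le\exp(-(L')^{0.99})$ for all $L'\ge L^4$.*

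*Proof.* By iteration it suffices to treat $L^4\le L'\le L^{16}$. All inequalities below hold for large $L$. Put
$$g=L^{0.99},\qquad N=\lfloor L'/L\rfloor,\qquad n=\lceil NL^{-0.02}\rceil,$$
$$\Lambda=\{x:\ -NL<x_1<(N+1)L,\ |x_\perp|<(L')^3\}.$$
If the walk leaves $\Lambda$ in layer $(N+1)L$, then it leaves $B_{L'}(0)$ through the front.

Call $x\in\Lambda$ *bad* if $q_L(x)>e^{-g/2}$. This has probability at most $e^{-g/2}$ and depends only on the environment in $B_L(x)$. Since $|\Lambda|$ is polynomial in $L$, the probability that there are $n$ bad sites with disjoint boxes is at most
$$(|\Lambda|e^{-g/2})^n\le e^{-ng/4}.$$
Fix $\omega$ outside this event and choose a maximal family of bad sites with disjoint boxes. It has fewer than $n$ members. Every bad site $x$ satisfies $|x_1-y_1|<2L$ and $|x_\perp-y_\perp|<2L^3$ for some member $y$.

*Exit through the back.* At most $4n$ of the layers $iL$ contain a bad site. In Lemma 3.2 take $r_i=1-\kappa^L$ for these layers and $r_i=e^{-g/2}$ for the others. Since $nL=o(Ng)$, the quenched probability of leaving $\Lambda$ in layer $-NL$ is at most
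$$(N+1)(2e^{-g/2})^{N-4n}\kappa^{-4nL}\le e^{-Ng/4}.$$

*Exit through the sides.* Put $R_i=8iNL^3$, so that $R_{2N+1}\le(L')^3$. Call $i\in\{1,\dots,2N\}$ *clean* if no bad site satisfies $\big||x_\perp|-R_i\big|\le3NL^3$. Each member of the maximal family accounts for at most one index which is not clean. So at least $N$ indices are clean.

Let $i$ be clean, and suppose the walk is still in $\Lambda$ when its transversal distance first equals $R_i$. At most $2N+1$ successive front exits from boxes $B_L(\cdot)$ take it to layer $(N+1)L$ before this distance reaches $R_{i+1}$. The centres of these boxes are not bad, so this fails with probability at most $(2N+1)e^{-g/2}$. By the strong Markov property, exit through the sides has probability at most
$$\big((2N+1)e^{-g/2}\big)^N\le e^{-Ng/4}.$$

Thus $a(L')\le3e^{-ng/4}$. Finally $ng\ge\frac12L'L^{-0.03}\ge\frac12(L')^{0.9925}$, which proves the lemma. ∎

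For $L_0\ge L_*$ let $\mathcal U(L_0)$ be the set of $\mu\in\mathcal M$ such that $a(L_0)<\exp(-L_0^{0.99})$ on $\mathbb Z^d$. The variable $q_{L_0}(0)$ is a continuous function of finitely many $\omega_x$. Hence $\mathcal U(L_0)$ is open. Moreover $a(L_0)$ is the same for all $m>2L_0^3+1$.

**Convention.** Until the end of Section 6 we assume that $\mu\in\mathcal U(L_0)$ and $2L_0^3+1<m\le\infty$. Constants, and the meaning of "large", depend only on $d,\kappa,L_0$ and on any indicated parameters.

**Lemma 5.2.** *(a) For $j\ge r\ge L_0^4$,*
$$\mathbf P(Z_k\le j-r\text{ for some }k\ge T_j)\le Cj^{3d}\exp(-r^{0.99}/2).$$

*(b) $Z_n\to+\infty$ almost surely, and $\mathbf P(D)\ge c$.*

*(c) The variable $X^*=\max_{k\le\tau_1}|X_k|$ satisfies $\mathbf P(X^*>t)\le C\exp(-ct^{1/12})$.*

*Proof.* (a) By Lemma 5.1 all $T_j$, $j\ge0$, are finite. Suppose the walk visits layer $j-r$ between $T_{j+i}$ and $T_{j+i+1}$. Then after $T_{j+i}$ it fails to leave $B_{r+i}(X_{T_{j+i}})$ through the front. A union bound over the front of $B_{j+i}(0)$ shows that this has probability at most
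$$a(j+i)+\big(2(j+i)^3\big)^{d-1}a(r+i).$$
Apply Lemma 5.1 and sum over $i\ge0$.

(b) The first claim follows from (a) with $r=\lceil j/2\rceil$. By Lemma 5.1 and (a) with $j=r$, there is a constant $r$ such that the walk stays above layer $-r$ forever with probability at least $1/2$. Forcing the first $r$ steps to be $e_1$ gives $\mathbf P(D)\ge\kappa^r/2$.

(c) Let $r$ be large. For $1\le i\le r$ consider the event that after $T_{ir}$ the walk reaches layer $(i+1)r$ before layer $ir-1$. By Lemma 3.1(a), its conditional probability given the past is $p_r\ge\mathbf P(D)$. If it occurs and $ir$ is not a regeneration layer, then the walk returns to layer $ir$ after $T_{(i+1)r}$. By (a) and (b),
$$\mathbf P(Z_{\tau_1}>r^2)\le(1-c)^r+Cr^{6d+1}\exp(-r^{0.99}/2)\le Ce^{-c\sqrt r}.$$
It remains to note that $\mathbf P(X^*>r^6)\le\mathbf P(Z_{\tau_1}>r^2)+a(r^2)$. ∎

## 6. Traps

Define the escape probabilities
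$$\psi_\ell(x)=\mathbb P_{\omega,x}(T_{x_1+\ell}<T_{x_1-1}),\qquad \psi(x)=\mathbb P_{\omega,x}(Z_k\ge x_1\text{ for all }k).$$
The next lemma is where the width of the strip is used.

**Lemma 6.1.** *For large integers $\ell\le m$,*
$$\mathbf P\big(\psi_\ell(0)<\exp(-\ell^{0.98})\big)\le\exp(-\ell^{3/2}).$$

*Proof.* *Step 1: one block.* We first work on $\mathbb Z^d$. Let $\theta\in\mathbb R^{d-1}$ be the mean transversal displacement of a piece with law (3.1), divided by its mean height. By Lemma 5.2 the radii of all pieces have bounded second moments, and $|\theta|\le C$.

Put $b=\lfloor\ell^{1/12}\rfloor$, and let $y=(b,y_\perp)$, where $y_\perp$ is a lattice point nearest to $b\theta$. Let
$$B=\{x:\ 0\le x_1<b,\ |x_\perp|\le b^2\},\qquad Y=-\ln\mathbb P_{\omega,0}(\text{the walk leaves }B\text{ at }y).$$
By (B), $0\le Y\le C_1b$. We claim that
$$\mathbf EY\le C_2b^{3/4}.\tag{6.1}$$

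Let $r=\lceil\sqrt b\rceil$. Let $A$ be the event that
$$Z_k\ge-r\quad\text{and}\quad|(X_k)_\perp-\theta Z_k|\le Cb^{3/4}\qquad\text{for all }k\le T_{b-1-r}.$$
At most $b$ pieces are involved. By Chebyshev's inequality, outside an event of probability $Cb^{-1/2}$, the first piece has radius at most $r$ and the others have radius at most $b^{3/4}$. The increments of $X_\perp-\theta Z$ over the pieces after the first are i.i.d. and centred. Kolmogorov's maximal inequality therefore gives $\mathbf P(A^c)\le Cb^{-1/2}$.

By Markov's inequality, outside a set of environments of probability $Cb^{-1/2}$, the translate of $A$ has probability at least $1/2$ under $\mathbb P_{\omega,re_1}$. On this event the walk from $re_1$ stays in $B$ and reaches layer $b-1$ within distance $Cb^{3/4}$ of $y$. Force $r$ steps at the beginning and at most $Cb^{3/4}$ steps at the end. This gives $Y\le Cb^{3/4}$ for such environments, and (6.1) follows.

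The block $B$ embeds in $S_m$, so (6.1) holds there as well.

*Step 2: parallel tubes.* Put $N=\lceil\ell/b\rceil$ and $J=\lfloor\ell/b^3\rfloor$. Consider the blocks
$$B+iy+3b^2te_2,\qquad 0\le i<N,\quad 0\le t<J .$$
They are disjoint in $S_m$, because $3b^2J\le3\ell/b\le m$. So the corresponding copies $Y_{i,t}$ of $Y$ are independent. The walk may first move inside layer $0$ to $3b^2te_2$ and then pass through the blocks with index $t$. Hence
$$-\ln\psi_\ell(0)\le C\ell/b+\min_{t}\sum_{i}Y_{i,t}.$$

By Hoeffding's inequality, each sum exceeds $(C_2+1)Nb^{3/4}$ with probability at most $\exp(-cNb^{-1/2})$. All $J$ sums do so with probability at most
$$\exp(-c\ell^2b^{-9/2})\le\exp(-\ell^{3/2}).$$
Outside this event, $-\ln\psi_\ell(0)\le C\ell b^{-1/4}\le\ell^{0.98}$. ∎

**Lemma 6.2.** *(a) If $m$ is large and finite, then $\mathbf E\,\psi(0)^{-m^{0.01}/32}<\infty$.*

*(b) For every $K\ge1$ there are $m_K$ and $C_K$ such that $\mathbf E\,\psi(0)^{-K}\le C_K$ for $m_K\le m\le\infty$.*

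*Proof.* (a) Put $h=m^{0.01}/8$, and write $\|\cdot\|_h$ for the norm in $L^h(\mathbf P)$. Let
$$f_i=\min_{x_1=im}\psi_m(x),\qquad r_i=\max_{x_1=im}\mathbb P_{\omega,x}(T_{(i-1)m}<T_{(i+1)m}),\qquad\rho_i=\frac{r_i}{1-r_i}\le\frac{r_i}{f_i}.$$
Since $f_i\ge\kappa^m$, Lemma 6.1 gives
$$\mathbf Ef_i^{-2h}\le\exp(2hm^{0.98})+m^{d-1}\exp(-m^{3/2})\kappa^{-2hm}\le2\exp(2hm^{0.98}).$$
By Lemma 5.1,
$$\mathbf Er_i^{2h}\le\mathbf Er_i\le m^{d-1}\exp(-m^{0.99}).$$
Since $2hm^{0.98}=m^{0.99}/4$, the Cauchy–Schwarz inequality yields $\|\rho_i\|_h\le1/2$ for large $m$.

The $\rho_i$ with even indices are independent, and so are those with odd indices. Hence $\|\rho_1\cdots\rho_k\|_{h/2}\le2^{-k}$. Lemma 3.2, with the upper endpoint tending to infinity, gives
$$\frac1{\psi(0)}\le\frac1{f_0}\,(1+\rho_1+\rho_1\rho_2+\dots).$$
Therefore
$$\|1/\psi(0)\|_{h/4}\le4\exp(m^{0.98}),\tag{6.2}$$
which proves (a).

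(b) We have
$$\psi(0)\ge\psi_\ell(0)-\mathbb P_{\omega,0}(Z_k\le0\text{ for some }k\ge T_\ell).$$
Apply Lemma 6.1 to the first term. Apply Lemma 5.2(a) with $j=r=\ell$, and Markov's inequality, to the second. For large integers $\ell\le m$ this gives
$$\mathbf P\big(\psi(0)<\tfrac12\exp(-\ell^{0.98})\big)\le C\exp(-\ell^{0.99}/4).\tag{6.3}$$

Summing over $\ell$ proves (b) for $m=\infty$. For finite $m$ it shows that the event $\{\psi(0)\ge\frac12\exp(-m^{0.98})\}$ contributes at most $C_K$ to $\mathbf E\psi(0)^{-K}$. Take $m$ so large that $2K\le h/4$. By (6.2), (6.3) and the Cauchy–Schwarz inequality, the complementary event contributes at most
$$C\,4^K\exp(Km^{0.98}-m^{0.99}/8)\le C_K.\qquad∎$$

**Lemma 6.3.** *For every $K\ge1$ there are $m_K$ and $C_K$ such that*
$$\mathbf E\tau_1^K+\mathbf E(\tau_2-\tau_1)^K\le C_K\qquad\text{for }m_K\le m\le\infty .$$

*Proof.* After each visit to $x$, the walk leaves $x$ forever with quenched probability at least $\kappa\psi(x+e_1)$. The total number $N_x$ of visits to $x$ is therefore dominated by a geometric variable with this parameter. By Lemma 6.2(b), $\|N_x\|_{2K}\le C_K$. Since $\tau_1\le\sum_xN_x1_{\{X^*\ge|x|\}}$, Lemma 5.2(c) gives
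$$\|\tau_1\|_K\le C_K\sum_x\mathbf P(X^*\ge|x|)^{1/(2K)}\le C_K' .$$
Finally, $\tau_2-\tau_1$ has the law of $\tau_1$ given $D$, and $\mathbf P(D)\ge c$. ∎

**Lemma 6.4.** *For large $m$, including $m=\infty$, the central limit theorem of Theorem 3(b) holds. The functions $V_\infty$ and $\sigma^2_\infty$ are continuous on $\mathcal U(L_0)$. Moreover $V_m\to V_\infty$ and $\sigma_m^2\to\sigma_\infty^2$ uniformly on $\mathcal U(L_0)$.*

*Proof.* By Lemma 6.3 the pieces have finite second moments. The law of large numbers and the central limit theorem follow from the regeneration structure as in [SZ, Sz1]. By (3.1), their parameters are
$$V_m=\frac{\sum_{\mathcal I}H(\gamma)W(\gamma)}{\sum_{\mathcal I}|\gamma|W(\gamma)},\qquad
\sigma_m^2=\frac{\sum_{\mathcal I}(H(\gamma)-V_m|\gamma|)^2W(\gamma)}{\sum_{\mathcal I}|\gamma|W(\gamma)} .$$
The variance is positive because $\mathcal I$ contains bridges of height $1$ with different lengths.

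The denominators are at least $1$, and $H(\gamma)\le|\gamma|$. By Lemma 6.3 with $K=3$, paths with $|\gamma|\ge n$ contribute at most $C/n$ to each sum. By Lemma 3.1(b), the weights of the finitely many remaining paths are continuous in $\mu$ and do not depend on $m\ge n$. The claims follow, first for $V_m$ and then for $\sigma_m^2$. ∎

## 7. Proofs of Theorems 2 and 3

**Lemma 7.1.** *If $\mathbf P_{\mu,\infty}(Z_n\to+\infty)>0$, then $\mu\in\mathcal U(L_0)$ for some $L_0\ge L_*$.*

*Proof.* Apply Theorem 1. If each of the first $L$ pieces has radius less than $L$, then the walk leaves $B_L(0)$ through the front. So $a(L)\le CLe^{-cL}$, with constants depending on $\mu$. ∎

### 7.1. Proof of Theorem 2

Fix $\varepsilon$, $K$ and $\mu_0\in\mathcal M$. We shall find a neighbourhood $\mathcal V$ of $\mu_0$, and constants $C,m_0$, such that
$$\mathbf P_{\mu,m}\Big(\sup_{k\ge n}\Big|\frac{Z_k}k-V_\infty(\mu_0)\Big|>\varepsilon\Big)\le Cn^{-K}\qquad(\mu\in\mathcal V,\ m_0\le m\le\infty,\ n\ge1).\tag{7.1}$$

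*Case 1: $\mathbf P_{\mu_0,\infty}(Z_n\to+\infty)>0$.* By Lemmas 7.1 and 6.4, we can choose $\mathcal V\subset\mathcal U(L_0)$ and $m_0$ such that $|V_m(\mu)-V_\infty(\mu_0)|\le\varepsilon/2$. Let $\bar t$ and $\bar h$ be the mean length and mean height under (3.1). Then $V_m=\bar h/\bar t$ and $1\le\bar h\le\bar t\le C$.

Fix a small $\delta>0$. Increase $m_0$ so that Lemma 6.3 applies to moments of order $2K+2$. The Marcinkiewicz–Zygmund inequality gives
$$\mathbf P\big(|\tau_i-i\bar t|+|Z_{\tau_i}-i\bar h|>\delta i\big)\le C\,i^{-K-1}.$$
With probability at least $1-Cn^{-K}$, none of these events occurs for $i\ge i_0=\lfloor n/(\bar t+1)\rfloor$. In that case $\tau_{i_0}\le n$. For $\tau_i\le k<\tau_{i+1}$ we have $Z_{\tau_i}\le Z_k\le Z_{\tau_{i+1}}$. Hence
$$|Z_k/k-V_m|\le C(\delta+1/i_0)\qquad\text{for all }k\ge n,$$
with $C$ independent of $\delta$. This proves (7.1) for large $n$, and small $n$ are absorbed in the constant.

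*Case 2: $\mathbf P_{\mu_0,\infty}(Z_n\to-\infty)>0$.* This reduces to Case 1 by reflection.

*Case 3: both probabilities vanish.* By (B), a walk which visits some layer infinitely often also visits layer $-1$, almost surely. So $\mathbf P_{\mu_0,\infty}(D)=0$. Choose $N\ge9/\varepsilon$, and then $R$ such that
$$\mathbf P_{\mu_0,\infty}(Z_k\ge0\text{ for all }k\le R)<(32N)^{-N}.$$
By Lemma 3.1(b), this inequality persists for $\mu$ near $\mu_0$ and all $m>R$. Its left side is an upper bound for $p_R$. So Theorem 4(b) applies to all these $\mu$ and $m$, with the same $N$ and $R$. The same argument applies to $-Z$. This shows that $V_\infty(\mu_0)=0$ and proves (7.1).

Taking $m=\infty$ and $n\to\infty$ in (7.1), we get
$$|V_\infty(\mu)-V_\infty(\mu_0)|\le\varepsilon\qquad\text{for }\mu\in\mathcal V.\tag{7.2}$$
Thus $V_\infty$ is continuous, and (7.1) holds with $V_\infty(\mu)$ and $2\varepsilon$ in place of $V_\infty(\mu_0)$ and $\varepsilon$. Finitely many of the neighbourhoods $\mathcal V$ cover $\mathcal M$. This proves the theorem. ∎

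### 7.2. Proof of Theorem 3

By (7.2) the set $\{V_\infty\ge w\}$ is compact. By Lemma 7.1 it is covered by finitely many of the open sets $\mathcal U(L_0)$. Part (b) now follows from Lemma 6.4.

For finite $m$, the variable $\xi$ is dominated, given $\omega$, by a geometric variable with parameter $\kappa\min_{x_1=1}\psi(x)$. The layer is finite, so (a) follows from Lemma 6.2(a). For $m=\infty$ we use $\xi\le\tau_1$ and Lemma 6.3.

To prove (c), let $m<\infty$. Choose $\lambda>1$ such that the event $\omega_0(-e_1)\ge\lambda\,\omega_0(e_1)$ has probability $\beta>0$. With probability at least $\beta^{nm^{d-1}}$, this inequality holds at all sites of the layers $1,\dots,n-1$. Then $\lambda^{Z_k}$ is a supermartingale in these layers. So each excursion from layer $0$ reaches layer $n$ with quenched probability at most $\lambda^{1-n}$.

The walk does reach layer $n$. Hence $\xi\ge\lambda^{n-1}/2$ with quenched probability at least $1/2$, and
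$$\mathbf E\xi^h\ge\tfrac12\,\beta^{nm^{d-1}}(\lambda^{n-1}/2)^h\qquad\text{for all }n.$$
Letting $n\to\infty$ gives $s_m\le m^{d-1}\ln(1/\beta)/\ln\lambda$. ∎

## Appendix A. Proofs of the corollaries

### A.1. Proof of Corollary 1

Continuity of $v\cdot e_1$ is (7.2). The other components are treated by permuting the coordinates. Letting $n\to\infty$ in Theorem 2 gives $|V_m(\mu)-V_\infty(\mu)|\le\varepsilon$ for all $\mu$ and all $m\ge m_0$. ∎

### A.2. Proof of Corollary 2

Apply Theorem 2 with $\varepsilon=w/2$ and $K=1$. If $V_\infty(\mu)<w/2$, then $\mathbf P_{\mu,\infty}(Z_n\ge wn)\le C/n$. This is less than $w$ for $n>C/w$. ∎

### A.3. Proof of Corollary 3

On a bounded set of fields $h$, the laws $\mu^h$ have a common ellipticity constant and depend continuously on $h$. So $h\mapsto v(\mu^h)$ is continuous by Corollary 1.

Let $\omega^h_0$ be the tilted vector. Its relative entropy with respect to $\omega_0$ is non-negative, which gives
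$$\sum_e\omega_0^h(e)\,h\cdot e\ \ge\ \ln\sum_e\omega_0(e)\exp(h\cdot e)\ \ge\ |h|_\infty+\ln\kappa .$$
By the law of large numbers for martingales, $v(\mu^h)\cdot h\ge|h|_\infty+\ln\kappa$.

If $|y|_1<1$, it follows that $(v(\mu^h)-y)\cdot h>0$ on a sufficiently large sphere. By Brouwer's theorem, the continuous field $v(\mu^h)-y$ vanishes at some point inside this sphere. ∎

## References

[BDR] N. Berger, A. Drewitz, A. F. Ramírez, Effective polynomial ballisticity conditions for random walk in random environment, *Comm. Pure Appl. Math.* 67 (2014).

[BG] E. Bolthausen, I. Goldsheid, Recurrence and transience of random walks in random environments on a strip, *Comm. Math. Phys.* 214 (2000).

[DG1] D. Dolgopyat, I. Goldsheid, Quenched limit theorems for nearest neighbour random walks in 1D random environment, *Comm. Math. Phys.* 315 (2012).

[DG2] D. Dolgopyat, I. Goldsheid, Limit theorems for random walks on a strip in subdiffusive regimes, *Nonlinearity* 26 (2013).

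[ESTZ] N. Enriquez, C. Sabot, L. Tournier, O. Zindy, Quenched limits for the fluctuations of transient random walks in random environment on $\mathbb Z$, *Ann. Appl. Probab.* 23 (2013).

[G] I. Goldsheid, Linear and sub-linear growth and the CLT for hitting times of a random walk in random environment on a strip, *Probab. Theory Related Fields* 141 (2008).

[GR] E. Guerra, A. F. Ramírez, A proof of Sznitman's conjecture about ballistic RWRE, *Comm. Pure Appl. Math.* 73 (2020).

[K] H. Kesten, On the number of self-avoiding walks, *J. Math. Phys.* 4 (1963).

[KKS] H. Kesten, M. V. Kozlov, F. Spitzer, A limit law for random walk in a random environment, *Compositio Math.* 30 (1975).

[O1] OpenAI, A directional zero–one law under strict ellipticity, preprint (September 2026), github.com/openai/math.

[O2] OpenAI, Directional transience implies ballisticity, preprint (September 2026), github.com/openai/math.

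[PS] J. Peterson, G. Samorodnitsky, Weak quenched limiting distributions for transient one-dimensional random walk in a random environment, *Ann. Inst. H. Poincaré Probab. Statist.* 49 (2013).

[RRSW] A. F. Ramírez, L. Rolla, C. Sabot, W. Weng, Local geometry of large deviations near the origin of random walks in random environment, arXiv:2612.31284.

[Ro] A. Roitershtein, Transient random walks on a strip in a random environment, *Ann. Probab.* 36 (2008).

[So] F. Solomon, Random walks in a random environment, *Ann. Probab.* 3 (1975).

[Sz1] A.-S. Sznitman, Slowdown estimates and central limit theorem for random walks in random environment, *J. Eur. Math. Soc.* 2 (2000).

[Sz2] A.-S. Sznitman, On a class of transient random walks in random environment, *Ann. Probab.* 29 (2001).

[Sz3] A.-S. Sznitman, An effective criterion for ballistic behavior of random walks in random environment, *Probab. Theory Related Fields* 122 (2002).

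[SZ] A.-S. Sznitman, M. Zerner, A law of large numbers for random walks in random environment, *Ann. Probab.* 27 (1999).

[Z] M. Zerner, A non-ballistic law of large numbers for random walks in i.i.d. random environment, *Electron. Comm. Probab.* 7 (2002).

[ZM] M. Zerner, F. Merkl, A zero-one law for planar random walks in random environment, *Ann. Probab.* 29 (2001).
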